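# An approximation scheme for integer multiflows and disjoint paths in fully planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time approximation scheme for maximum integer multiflow, maximum edge-disjoint paths and maximum vertex-disjoint paths when the supply and demand edges together form a planar graph. The best previous ratio for the disjoint paths problems was $3+\varepsilon$. The same proof gives approximation schemes for packing edge-disjoint or vertex-disjoint odd cycles in planar graphs.

## 1. Introduction

Let $G$ be an undirected graph with a set $D$ of *demand* edges. The other edges are *supply* edges. A *$D$-cycle* is a cycle with exactly one demand edge. An integer multiflow is a multiset of $D$-cycles that respects given edge capacities. The instance is *fully planar* if $G$, including $D$, is planar.

**Previous results.** Fully planar instances were introduced by Seymour [Sey]. Middendorf and Pfeiffer [MP] proved that both disjoint paths problems remain NP-hard on them. The dual problem, minimum multicut, has an approximation scheme by Klein, Mathieu and Zhou [KMZ]. For the flow problem only constant factors were known:

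- Huang, Mari, Mathieu, Schewior and Vygen [HMMSV] obtained ratio 32.
- Garg, Kumar and Sebő [GKS] obtained ratio 4.
- Garg and Kumar [GK] used half-integral duals to find an integer flow worth at least a quarter of a minimum multicut.
- Schlomberg, Thiele and Vygen [STV] obtained ratio $3+\varepsilon$ for edge-disjoint and for vertex-disjoint paths. To my knowledge this is the best known ratio.

The standard linear program has integrality gap at least 2 [GKS] and below 3.5 [Sch]. So no comparison with that program can prove a ratio below 2.

For odd cycles in planar graphs, the best ratios I know are 2 in the edge-disjoint case [KV, FHRV] and $3+\varepsilon$ in the vertex-disjoint case [STV].

**Theorem 1.** *For every fixed $\varepsilon>0$, each of the following problems has a deterministic polynomial-time algorithm that returns a solution of value at least $(1-\varepsilon)\mathrm{OPT}$.*

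1. *Maximum integer multiflow in fully planar instances, with arbitrary integer capacities on supply and demand edges. This includes maximum edge-disjoint paths.*
2. *Maximum vertex-disjoint paths in fully planar instances.*
3. *Maximum packing of edge-disjoint, or of vertex-disjoint, odd cycles in a planar graph.*

No capacity is violated. By [MP], problems 1 and 2 have no fully polynomial scheme unless P = NP, so Theorem 1 settles their approximability. The exponent of the running time grows very quickly with $1/\varepsilon$. The theorem does not determine the integral flow–multicut gap.

**Outline.** A family of cycles that nearly satisfies the cut constraints can be repaired at small loss (Section 3). We use this to reduce to a connected case (Section 4) and to discard most capacity constraints (Section 5). The relaxed instance splits into small pieces joined by a few uncapacitated hubs (Section 6), where a configuration LP is nearly integral (Section 7). The relaxation depends on a guess of where the optimum's demands lie. The LP's dual prices let us learn a good guess by reweighting (Section 8).

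Section 4 adapts moat growing [GW1] and prize-collecting clustering [BHM]. Lemma 7 is in the spirit of region decompositions [AFN]. The reweighting follows Clarkson [Cla].

## 2. Setting and tools

An *instance* consists of a connected loopless plane multigraph $G$, an edge set $D$, and vertex sets $X\subseteq U$. The *label* of a walk is its number of traversals of $D$-edges. Labels are computed in $\mathbb Z_{\ge0}$ in *path mode* and in $\mathbb Z_2$ in *parity mode*. A cycle is *good* if its label is 1.

In both modes, a sum of labels that equals 1 has a summand equal to 1. In particular, every closed walk of label 1 contains a good cycle.

A *packing* is a family of good cycles in which each vertex of $U$ lies on at most one cycle. Let $\nu$ be the maximum size of a packing, and let $k=|X|$. We require:

- Every edge has an end in $U$.
- $X$ meets every good cycle. Hence $\nu\le k$.
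- In path mode, $G-D$ is connected. In parity mode, every edge of $D$ has an end in $X$.

**Theorem 2.** *For every fixed $\varepsilon>0$, a packing of size at least $\nu-\varepsilon k$ can be found in polynomial time.*

*Proof of Theorem 1 from Theorem 2.* For problem 1 on a graph with $m$ edges, compute a basic optimal fractional flow. It uses at most $m$ cycles. If its value is at least $m/\varepsilon$, round it down. Otherwise truncate all capacities at $\lceil m/\varepsilon\rceil$ and replace each edge by parallel unit edges.

For the path problems, treat each component of the supply graph separately. For odd cycles, treat each component of the graph separately. In the vertex-disjoint problems put $U=V(G)$. In the edge-disjoint problems, subdivide each edge and let $U$ be the set of new vertices. One half of each demand edge remains a demand edge.

All these cycle families are uncrossable. Goemans and Williamson [GW2] find a transversal $X\subseteq U$ of size at most 3 times the fractional optimum. The fractional optimum is at most $5\nu$ [STV, Theorem 5]. So $k\le15\nu$.

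For odd cycles, 2-colour the original graph so that every monochromatic edge is met by the transversal. Put each monochromatic edge, or one half of it, in $D$. The good cycles are then the originally odd ones. Now apply Theorem 2 with $\varepsilon/15$. ∎

We use four known facts.

- **(T1)** [Kle] Fix $\eta>0$. Given an edge-weighted planar graph and a set of terminals, one can find in polynomial time a subgraph that preserves terminal distances within a factor $1+\eta$. Its weight is $O_\eta(1)$ times that of a minimum Steiner tree.
- **(T2)** [LT] For every $\theta>0$ there is an $r$ with the following property. From any planar graph on $n$ nodes one can remove, in polynomial time, at most $\theta n$ nodes so that every remaining component has at most $r$ nodes.
- **(T3)** [RS] Given a bounded number of vertex pairs and a vertex set $Z$, one can find in polynomial time walks joining the pairs that visit each vertex of $Z$ at most once in total, if such walks exist. To reduce this to disjoint paths, duplicate the vertices outside $Z$.
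- **(T4)** (Euler's formula) Suppose one side of a simple planar bipartite graph has $n$ nodes. Then the other side has at most $2n$ nodes of degree at least 3, and its nodes of degree 2 have at most $3n$ distinct neighbourhoods.

## 3. Repairing an almost feasible family

For a set $S$ of faces, let $\partial S$ be the set of edges with exactly one side in $S$. Let $\operatorname{lab}(S)=|\partial S\cap D|$, read according to the mode. Call $S$ *good* if $\operatorname{lab}(S)=1$. Since $\partial S$ has even degrees, it then contains a good cycle. Conversely, the interior of a good cycle is a good set.

Let $W$ be the set of faces incident with an edge of $D$. The label of $S$ depends only on $S\cap W$.

A set $S$ *splits* a vertex $v$ if it contains some but not all faces at $v$. Equivalently, $\partial S$ meets $v$. For a family $\mathcal S$, with repetitions allowed, let $\operatorname{sep}_{\mathcal S}(f,g)$ be the number of members containing exactly one of the faces $f,g$. This is a pseudometric.

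Let $\Gamma$ be the graph on the faces in which two faces are adjacent if they share a vertex of $U$. It is connected. Let $d$ be its metric. The interiors of a packing satisfy $\operatorname{sep}\le d$.

**Lemma 3.** *Let $0<\eta\le\frac12$, and let $d'\le d$ be an integer-valued pseudometric on the faces. Let $\mathcal S$ be a family of good sets with $\operatorname{sep}_{\mathcal S}\le(1+\eta)d'$ on $W\times W$. In polynomial time we can find a family $\mathcal S'$ of at least $(1-4\eta)|\mathcal S|$ good sets such that*

- *$\operatorname{sep}_{\mathcal S'}\le d'$ on all pairs of faces, and*
- *each vertex of $U$ is split by at most one member of $\mathcal S'$.*

*In particular, we obtain a packing of size $|\mathcal S'|$.*

*Proof. Uncrossing.* Suppose $S,S'\in\mathcal S$ cross, meaning that all four corners of their Venn diagram are nonempty. Then two opposite corners are good:

- In parity mode, the labels of any two adjacent corners add up to 1.
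- In path mode, the $D$-edges between different corners form either one diagonal edge or a two-edge path between opposite corners.

Replace $S,S'$ by these two corners. No value of $\operatorname{sep}$ increases, and the value drops for pairs taken from the other two corners. So after polynomially many steps the family is cross-free.

A cross-free family is represented by a tree $T$ and a map $\varphi$ from the faces to $V(T)$. Its members correspond to the edges of $T$, and $\operatorname{sep}(f,g)=d_T(\varphi f,\varphi g)$.

*Thinning.* Root $T$, put $p=\lfloor1/(2\eta)\rfloor$, and classify the edges by depth modulo $p$. Contract the smallest class. This loses a fraction at most $1/p\le4\eta$.

Let $f,g\in W$ have had tree distance $t>d'(f,g)$. The excess $t-d'(f,g)$ is an integer at most $\eta t$, so it is at most $\lfloor t/(2p)\rfloor$. The tree path has a monotone part of length at least $t/2$, so it loses at least $\lfloor t/(2p)\rfloor$ edges. Hence now $d_T(\varphi f,\varphi g)\le d'(f,g)$ on $W$.

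*Extension.* Keep $\varphi$ on $W$ and redefine it on the other faces one at a time. For a new face $f$, consider the balls of radius $d'(f,g)$ about $\varphi(g)$, for all faces $g$ already mapped. They meet pairwise by the triangle inequality. Subtrees of a tree have the Helly property, so the balls share a vertex. Take it as $\varphi(f)$.

Let $\mathcal S'$ consist of the sets defined by the edges of $T$. They are good because $\varphi$ is unchanged on $W$. The faces at a vertex of $U$ have images at pairwise distance at most 1, so at most one edge of $T$ separates them. ∎

The proof works with any edge set in place of $D$.

## 4. Reduction to one atom

Consider the faces incident with a vertex of $X$ or an edge of $D$. Link two of them if they share a vertex of $X$ or an edge of $D$. The resulting components are the *atoms*. We call the vertices of $X$ *tokens*. Each token and each $D$-edge belongs to exactly one atom, and
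$$\operatorname{lab}(S)=\sum_{\text{atoms }\alpha}\operatorname{lab}(S\cap\alpha).$$
Moreover:

$(*)$ *If $\operatorname{lab}(S\cap\alpha)=1$, then $S$ splits a token of $\alpha$.*

Indeed, $\partial(S\cap\alpha)$ contains a good cycle, hence a token. That token has a face in $\alpha$, so all its faces are in $\alpha$.

Every atom has a token. This is immediate in parity mode. In path mode it follows from $(*)$, since every demand lies on a good cycle.

**Proposition 4.** *Theorem 2 follows from its special case for instances with exactly one atom.*

### 4.1 Two coupled growth processes

Fix an integer $b\ge4$ and put $\beta=10b(b+1)$. Let $\bar\Gamma$ be $\Gamma$ with each atom identified to one node. We maintain an *outer* and an *inner* partition of $V(\bar\Gamma)$. Both start as singletons.

Each token $a$ has a counter $t(a)$, initially 0. The token is *busy* if $t(a)<2b$ and $t(a)\ne b$. An outer class is *live* if it contains a token with $t(a)<\beta$, and *dead* otherwise.

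In each round, every live class chooses one of its tokens $a$ with $t(a)<\beta$, a busy one if possible, and does the following.

1. Declare the class an *outer layer* of $a$.
2. If $t(a)<2b$, declare the inner class containing $a$ an *inner layer* of $a$.
3. If $t(a)=b$, record that inner class as $I_a$.
4. Increase $t(a)$ by one.

At the end of the round, each of its outer layers merges with all adjacent outer classes. Each of its inner layers merges with all adjacent inner classes. We stop when no class is live.

By induction, the inner partition always refines the outer one. Each token gets $\beta$ outer layers and $2b$ inner layers. Each edge leaves at most two outer layers. We also maintain an outer and an inner forest whose components are the classes. Each forest edge is chosen to leave a layer of the round in which it is added.

Let $\Omega(a)$ be the first dead outer class containing $a$. It contains all layers of $a$. A *cluster* $K$ consists of all tokens with the same set $\Omega(a)=:\Omega_K$. We identify $K$ with the union of the atoms of its tokens.

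If $a'\in\Omega(a)$, then $\Omega(a')\subseteq\Omega(a)$. Thus, for a token $a\in\Omega_K\setminus K$, the set $\Omega(a)$ is disjoint from $K$. Let $d_K$ be the pseudometric obtained from $\Gamma$ by identifying each set $I_a$ with $a\in\Omega_K\setminus K$ to a point.

**Lemma 5.**

(a) *For $f,g\in W$, at most $2d(f,g)/b$ tokens $a$ have a set $I_a$ that separates $f$ from $g$.*

(b) *Some forest in $\bar\Gamma$ with at most $2\beta k$ edges connects each cluster.*

(c) *Let $\mathcal S$ be the interiors of a family of cycles that are disjoint on $U$. In path mode, assume that all their $D$-edges belong to the cluster $K$. Then $\operatorname{sep}_{\mathcal S}\le(1+1/b)d_K$ on the faces of $K$.*

*Proof.* (a) Let $I_{a_1}\subseteq\dots\subseteq I_{a_s}$ be the sets containing $f$ but not $g$, in order of recording. When $I_{a_i}$ is recorded, no token in its outer class is busy.

So a token in the atom of $f$ has had at least $b$ inner layers before $I_{a_1}$ is recorded. Hence $I_{a_1}$ contains the ball of radius $b$ about $f$. Likewise, the counter of $a_{i-1}$ has risen from $b$ to at least $2b$ before $I_{a_i}$ is recorded. Hence $I_{a_i}$ contains the $b$-neighbourhood of $I_{a_{i-1}}$. It follows that $sb\le d(f,g)$. The same holds with $f$ and $g$ exchanged.

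(b) Take the union of the outer-forest paths between atoms of the same cluster. Fix a round and contract its outer classes. The result is still a forest.

A dead class contains every cluster that it meets, so it is not a leaf. Therefore the degrees of the live classes sum to at most twice their number. Every forest edge leaves some outer layer, and there are $\beta k$ outer layers. Summing over the rounds gives the bound.

(c) Let $f,g$ be faces of $K$, and take a path of length $m=d_K(f,g)$ in the identified graph. The maximal identified sets are disjoint, and the path visits each at most once. Fill in each visit with a path of the inner forest. This gives a walk $\gamma$ in $\bar\Gamma$.

Let $A$ be the set of tokens having an inner layer that lies in an identified set and meets a filling path. Each filling edge leaves such a layer. A layer is connected in the inner forest, so at most two filling edges leave it. Hence there are at most $4b|A|$ filling edges.

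Every token of an atom on a filling path lies in $A$, by its first inner layer. Such an atom is outside $K$, so a cycle of our family that separates two of its faces passes through one of its tokens. Therefore
$$\operatorname{sep}_{\mathcal S}(f,g)\le m+(4b+1)|A|.$$

For $a\in A$, the last $\beta-2b$ outer layers of $a$ contain all its inner layers. They lie in $\Omega(a)$, which misses $f$. So $\gamma$ has an edge leaving each of them, and
$$(\beta-2b)|A|\le2(m+4b|A|).$$
Thus $|A|\le m/(5b^2)$, which proves (c). ∎

### 4.2 Proof of Proposition 4

A *group* $J$ is the union of the atoms in one component of the forest of Lemma 5(b). It is a union of clusters. Form an instance for $J$ by deleting the $D$-edges of the other groups (path mode) or by removing them from $D$ (parity mode). Let $\nu_J$ be its optimum.

By $(*)$, the tokens of $J$ meet all good cycles of this instance. For each forest edge of the component, add to these tokens a vertex of $U$ that realises the edge. Call the resulting set $X_J$. With this transversal the instance has one atom, and $\sum_J|X_J|\le(2\beta+1)k$. Every good cycle of $G$ is good for some group, so $\sum_J\nu_J\ge\nu$.

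Solve each group's instance with additive error $\delta|X_J|$. Assign the interior $S$ of each cycle found to a cluster $K\subseteq J$ with $\operatorname{lab}(S\cap K)=1$.

For each cluster $K$, apply Lemma 3 to its sets, using the $D$-edges of $K$, $d'=d_K$ and $\eta=1/b$. Lemma 5(c) supplies the hypothesis. We obtain a family $\mathcal S_K$ with three properties:

- every member has $\operatorname{lab}(S\cap K)=1$;
- $\operatorname{sep}_{\mathcal S_K}\le d_K$;
- each token is split by at most one member.

It remains to combine these families. The atoms and the sets $I_a$ form a laminar family. Given $S\in\mathcal S_K$, descend through this family from the set of all faces, always moving to a child $B$ with $\operatorname{lab}(S\cap K\cap B)=1$. The descent ends at an atom $\alpha\subseteq K$ and visits every set $I_a$ containing $\alpha$.

By $(*)$, $S$ splits a token $a(S)$ of $\alpha$. Different sets receive different tokens. Put
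$$S^*=S\cap I_{a(S)}.$$
An atom in $I_{a(S)}\setminus K$ has $d_K$-diameter 0, so it contributes label 0. Hence $S^*$ is good.

Let $f,g\in W$. If $S^*$ separates them, then one of two things happens:

1. $I_{a(S)}$ separates them; or
2. both lie in $I_{a(S)}$, and $S$ separates them.

By Lemma 5(a), the first case occurs at most $2d(f,g)/b$ times.

All sets in the second case come from one cluster. Otherwise we would have $f,g\in I_a\subseteq I_{a'}$ with $a\in K$ and $a'\in K'\ne K$. Then $a\in\Omega_{K'}\setminus K'$, so $d_{K'}(f,g)=0$, and no member of $\mathcal S_{K'}$ separates $f$ from $g$. So the second case occurs at most $d(f,g)$ times.

Apply Lemma 3 with $\eta=2/b$ to all the sets $S^*$. The resulting packing has size at least $\nu-\delta(2\beta+1)k-12k/b$. Choose $b$ large and then $\delta$ small. ∎

## 5. A relaxation

From now on there is one atom. If $k\le2$, we solve the instance exactly by guessing the at most four $D$-edges used and applying (T3). So assume $k\ge3$.

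Fix $\eta\le\frac14$ with $1/\eta$ an integer, and fix an integer $M\ge1$. Put
$$C=1600/\eta^4,\qquad L=12M/\eta .$$
A *constant* may depend on $\eta$ and $M$ only. In path mode we are also given positive weights $w$ on $D$ with total $Ck$.

**Cells.** There are no cells in parity mode. In path mode, consider a face $F$ of $G-D$ that contains demands. The ends of these demands occur in cyclic order around $F$. Give each end the weight of its demand.

Split this sequence greedily into intervals, called *cells*. Each cell has weight at most 1 or consists of a single end. A cell is *solitary* if it is the only cell of its face. Two successive cells of the greedy order have total weight more than 1, so at most $6Ck$ cells are not solitary.

Subdivide each demand twice, with one new point for each end. Join the points of consecutive ends of a cell by edges drawn along the boundary of $F$, and contract these edges. We obtain a connected plane graph $G^\circ$, possibly with loops, in which each cell is a vertex. In parity mode let $G^\circ=G$.

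Walks of $G$ give walks of $G^\circ$. A cycle *meets* a cell if its demand has an end in that cell. Each face of $G^\circ$ comes from a part of a face of $G$, and faces outside $W$ are unchanged.

Give capacity 1 to the vertices of $U$, capacity $M$ to the cells, and infinite capacity to all other vertices. Let $R$ be the vertex–face incidence graph of $G^\circ$, with one edge per corner. It is plane. An edge of $R$ at a vertex $v$ has length $\operatorname{cap}(v)/2$.

Let $\Sigma_0$ consist of $X$ and the non-solitary cells. We claim:

1. Every face of $G^\circ$ that comes from $W$ is within distance $M+\frac12$ of $\Sigma_0$, by a path whose vertices are cells or tokens.
2. $\Sigma_0$ has a Steiner tree in $R$ of length at most $2M|\Sigma_0|$.

Both claims are immediate in parity mode. In path mode, every face coming from $W$ is incident with a cell. So, for $F$ as above, each token on the boundary of $F$ shares a face with a cell of $F$. There is such a token, since the boundary of $F$ contains a path between the ends of a demand. This proves claim 1.

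Consecutive cells of $F$ also share a face. Since there is only one atom, $\Sigma_0$ is therefore connected by links that pass through one face, or through two faces and a solitary cell. Each link has length at most $2M$. This proves claim 2.

Apply (T1) to the finite-length edges of $R$ with terminals $\Sigma_0$, and keep the component containing the terminals. Let $\Sigma\supseteq\Sigma_0$ be the set of vertices of $G^\circ$ in this spanner. All edge lengths are at least $\frac12$, so $|\Sigma|=O(k)$.

Let $Z$ consist of $\Sigma$, all cells, and all vertices of $U$ incident with a face $f$ of $G$ with $d(f,W)<L$. A *relaxed packing* is a family of good cycles of $G$ in which each $z\in Z$ is met by at most $\operatorname{cap}(z)$ cycles. It has at most $k$ members, since $X\subseteq Z$.

**Lemma 6.** *A relaxed packing can be turned into a packing in polynomial time, losing at most $8\eta k$ cycles.*

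*Proof.* By Lemma 3, it suffices to show that the interiors satisfy $\operatorname{sep}\le(1+2\eta)d$ on $W$. Split a shortest path of $\Gamma$ at its faces in $W$. It is then enough to consider a path from $f\in W$ to $g\in W$, of length $s$, with no inner face in $W$.

If $s\le L$, all vertices of $U$ that realise its edges lie in $Z$. So $\operatorname{sep}(f,g)\le s$.

Suppose $s>L$. Two faces at a vertex $z\in Z$ are separated by at most $\operatorname{cap}(z)$ cycles. For a cell, this holds because one can pass between its faces by crossing only demands with an end in that cell. So $\operatorname{sep}(f,g)$ is at most the length of any walk in $R$ from a part of $f$ to a part of $g$ whose vertices all lie in $Z$.

Our path lifts to a path of length $s$ in $R$. Move both of its ends to $\Sigma_0$, at cost at most $2M$ each, and join them in the spanner. This gives
$$\operatorname{sep}(f,g)\le4M+(1+\eta)(s+4M)\le(1+\eta)s+12M\le(1+2\eta)s.\qquad∎$$

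## 6. Decomposing the relaxation

A *region* is a component of $G^\circ-Z$. It is a connected subgraph of $G$ with no $D$-edge, and it is uncapacitated in the relaxation. Distinct regions are not adjacent.

**Lemma 7.** *We can compute a set $Y$ with $\Sigma\subseteq Y\subseteq Z$ and a set $\mathcal R$ of regions, with $|Y|+|\mathcal R|=O(k)$, such that the following holds. Each component of $G^\circ-Y-\bigcup\mathcal R$ is adjacent to at most one member of $\mathcal R$, and its neighbours in $Y$ have total capacity at most $16L$.*

We call these components *blobs*.

*Proof.* Let $H$ be the subgraph of $R$ formed by the edges at $Z$. By claim 1 and the definition of $Z$, every node of $H$ is within distance $L+2M$ of $\Sigma$ in $H$. Since $H$ contains the spanner, it is connected.

The faces of $R$ are quadrilaterals, one for each edge of $G^\circ$. So a face of $H$ is either one of these quadrilaterals, or it contains exactly one region together with the edges incident with that region.

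Let $\Phi$ be a shortest-path forest of $H$ with root set $\Sigma$. The vertices on a root path have total capacity at most $L+3M\le2L$.

Let $H^*$ be the plane dual of $H/\Phi$. Its nodes are the faces of $H$. It is connected and has cycle rank $|\Sigma|-1\ge2$. Obtain its *core* by repeatedly deleting leaves. Call a node *branching* if it has degree at least 3 in the core.

There are at most $2|\Sigma|$ branching nodes. The set $E_0$ of core edges incident with them has size at most $6|\Sigma|$. Every cycle of $H^*$ meets $E_0$, so $H^*-E_0$ is a forest. Each of its components is of one of two kinds:

- It has no branching node, and it carries exactly two ends of $E_0$-edges.
- It has one branching node, and that node carries all its ends of $E_0$-edges.

View $E_0$ as a set of edges of $H$. Let $H_0$ consist of $E_0$ and the root paths of the ends of these edges. By plane duality, $H_0$ is connected and contains $\Sigma$, and its faces correspond to the components of $H^*-E_0$. Put $Y=Z\cap V(H_0)$. Let $\mathcal R$ be the set of regions contained in branching nodes. The size bound follows.

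The boundary walk of a face of $H_0$ alternates between $E_0$-edges and *stretches* in $\Phi$. Only a root can have degree 1 in $H_0$, so each stretch lies in two root paths.

The drawing of $G^\circ$ meets $H_0$ only in $Y$. So a blob, with its incident edges, lies in a single face $A_0$ of $H_0$. That face contains at most one member of $\mathcal R$. There are three cases.

- $A_0$ contains no branching node. Then it has two stretches.
- Its branching node is a quadrilateral of $R$. Then it has at most four stretches.
- Its branching node $A$ contains a region. Draw a star inside $A$ to the midpoints of the $E_0$-edge sides on the boundary of $A_0$. The star cuts $A_0$ into sectors with one stretch each. The blob and its edges to $Y$ avoid $A$, so they lie in one sector.

In every case, the blob's neighbours in $Y$ lie on at most eight root paths. ∎

**Lemma 8.** *We can compute a set $Y_0\subseteq Y$, a subset of $\mathcal R$ whose members we call hubs, and a number $r$ bounded by a constant $\bar r$, with the following properties. Call the components of $G^\circ$ minus $Y_0$ and the hubs the pieces. Then:*

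1. *$M|Y_0|\le\eta k$.*
2. *Every piece contains at most $r$ vertices of $Y$.*
3. *The number $N$ of pairs of hubs adjacent to a common piece satisfies $2N(rM+1)\le\eta k$.*

*Proof.* Contract every blob and every member of $\mathcal R$, delete loops and parallel edges, and keep one blob node for each distinct neighbourhood. By (T4), the resulting planar graph $\hat G$ has at most $ck$ nodes and degree sum at most $ck$, for a constant $c$. Blob nodes have degree at most $\rho=16L+1$.

For a node $v$ of $\hat G$, define $Y(v)\subseteq Y$ as follows.

- If $v\in Y$, then $Y(v)=\{v\}$.
- If $v$ is a blob, $Y(v)$ is its set of neighbours in $Y$.
- If $v\in\mathcal R$, then $Y(v)$ is the set of $Y$-nodes adjacent to $v$ or to a blob adjacent to $v$.

In all cases $|Y(v)|\le\rho\deg(v)$.

Put $\theta=\eta/(3M\rho)$ and $\Delta_0=\rho$. Given $\Delta_i$, let $r_i$ be the component bound of (T2) for the fraction $\theta/(c\Delta_i)$. Choose $\Delta_{i+1}>\Delta_i$ so large that
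$$\frac{c}{\Delta_{i+1}}\le\frac{\eta}{3M}\qquad\text{and}\qquad\frac{10c}{\Delta_{i+1}}(r_i\Delta_i)^2(r_iM+1)\le\eta .$$
For some $i<\lceil c/\theta\rceil$, the nodes with degree in $(\Delta_i,\Delta_{i+1}]$ have total degree at most $\theta k$. Fix this $i$ and put $r=r_i$.

Apply (T2) to the subgraph induced by the nodes of degree at most $\Delta_i$. Call a node *cut* if it lies in the separator or has degree in $(\Delta_i,\Delta_{i+1}]$. The cut nodes have total degree at most $2\theta k$.

The hubs are the members of $\mathcal R$ of degree above $\Delta_{i+1}$. Let $Y_0$ consist of the $Y$-nodes of degree above $\Delta_{i+1}$, together with $Y(v)$ for every cut node $v$. Then $|Y_0|\le ck/\Delta_{i+1}+2\rho\theta k$, which gives property 1.

Two $Y$-vertices of one piece are joined in $\hat G$ by a path that avoids $Y_0$ and the hubs. Because a blob has at most one neighbour in $\mathcal R$, this path contains a node of $Y(v)$ for each of its nodes $v$. So it has no cut node, and all its nodes have degree at most $\Delta_i$. This gives property 2.

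A piece with no $Y$-vertex is adjacent to at most one hub. For any other piece, every adjacent hub is adjacent to one of the piece's $Y$-vertices or to a blob next to one. So each piece is adjacent to at most $r\Delta_i$ hubs. There are $h\le ck/\Delta_{i+1}$ hubs, and (T4) gives $N\le3h+2h(r\Delta_i)^2$. Property 3 follows. ∎

## 7. A nearly integral linear program

Let $G'$ be $G$ with each hub contracted to a vertex. A *strand* is a walk in $G'$ that meets no vertex or cell of $Y_0$ and is of one of two types.

- An *open* strand joins two distinct hubs, visits no hub in between, and has label 0 or 1.
- A *closed* strand is a closed walk of label 1 with at most one visit to a hub.

Read in $G^\circ$, a strand lies in a single piece apart from its hubs. It also contains a vertex of $Y$. For a closed strand this holds because $X\subseteq Y$. For an open strand it holds because a blob is adjacent to at most one member of $\mathcal R$.

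The *hub graph* has two edges, with labels 0 and 1, for each of the $N$ pairs in Lemma 8. Each open strand corresponds to one of these edges.

A *configuration* $\kappa$ of a piece $P$ is a family of strands in $P$ that visits each vertex of $Z\cap U$ at most once in total, and in which each cell is met by at most $M$ strands. It has at most $rM$ strands. Its *profile* records the number $c_\kappa$ of closed strands and, for each hub edge $e$, the number $a_\kappa(e)$ of corresponding open strands.

A configuration traverses a bounded number of $D$-edges. In path mode there is at most one per strand. In parity mode there are at most $2r$ in total, because each has an end in $X\cap P$. So we can list one configuration for every achievable profile in polynomial time: guess the $D$-edges and the edges at hubs, in order, and apply (T3).

Consider the following program, in which $Q$ ranges over the good cycles of the hub graph:
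$$\begin{aligned}
\lambda=\max\ &\sum_{P,\kappa}c_\kappa x_{P\kappa}+\sum_Qy_Q\\
\text{subject to }&\sum_\kappa x_{P\kappa}=1&&\text{for each piece }P,\\
&\sum_{Q\ni e}y_Q\le\sum_{P,\kappa}a_\kappa(e)x_{P\kappa}&&\text{for each hub edge }e,\\
&x,y\ge0.
\end{aligned}$$
By duality there are prices $p_e\ge0$ such that $p(Q)\ge1$ for every $Q$ and
$$\lambda=\sum_P\max_\kappa\Big(c_\kappa+\sum_ep_ea_\kappa(e)\Big).\tag{1}$$
A shortest good cycle can be found in polynomial time. So the ellipsoid method yields $p$ and a basic optimal solution $(x,y)$.

**Lemma 9.** *We have $\lambda\le2k$, and we can compute a packing of size at least $\lambda-9\eta k$.*

*Proof.* Apart from the one equation per piece, there are $2N$ constraints. Hence the number of pieces with fractional $x$, plus the number of positive $y_Q$, is at most $2N$.

Round $y$ down and give the fractional pieces the empty configuration. Then delete one hub cycle for each unit by which a hub-edge constraint is violated. The total loss is at most $2N(rM+1)\le\eta k$.

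Realise the remaining hub cycles by distinct open strands of the chosen configurations. Together with the closed strands, these are closed walks of label 1 in $G'$. Lift them to $G$ using paths inside the hubs, and take a good cycle from each.

The result is a relaxed packing of size at least $\lambda-\eta k$. So $\lambda\le(1+\eta)k$. Now apply Lemma 6. ∎

We next compare $\lambda$ with $\nu$. Fix an optimal packing $\mathcal O$. The *load* of a cell is the number of cycles of $\mathcal O$ that meet it. The loads sum to at most $2k$, but they may exceed $M$.

Put $M^+=M+\lceil2\bar r/\eta\rceil$. This depends only on $M$ and $\eta$. Classify each cycle of $\mathcal O$ by the largest load of a cell that it meets. The cycle is

- *light* if this load is at most $M$;
- *medium* if it lies in $(M,M^+]$;
- *heavy* if it exceeds $M^+$.

In parity mode all cycles are light.

**Lemma 10.** *Without knowing $\mathcal O$, we can mark at most $800k/\eta^2$ cells in polynomial time so that*
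$$\nu\le\lambda+3\eta k+\#\{\text{medium cycles}\}+\#\{\text{heavy cycles meeting a marked cell}\}.$$

Section 8 relies on the fact that the bound on the number of marked cells involves neither $M$ nor $C$.

*Proof.* In parity mode nothing is marked. In path mode, call an open strand *direct* if it is a path, has label 1, and contains no vertex of $Y\cap U$. Its *price* is the price of its hub edge.

The $Y$-vertices of a direct strand are one or both of the cells of its demand. The part before them lies in one blob, and so does the part after them. So the strand meets at most two blobs, and each is adjacent to one of the strand's cells in $Y$.

Greedily choose a maximal family $\mathcal F$ of direct strands of price at least $\eta$, no two of which share a blob or a cell of $Y$. Each step needs only a reachability test for each demand and each pair of hubs. The members of $\mathcal F$ in any one piece form a configuration. So (1) gives $\eta|\mathcal F|\le\lambda\le2k$.

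Mark the following cells:

- the cells in $Y_0$;
- the cells in $Y$ that lie on a member of $\mathcal F$;
- the cells in $Y$ adjacent to a blob met by a member of $\mathcal F$.

By Lemma 7, a blob is adjacent to at most $16L/M=192/\eta$ cells. So the number of marked cells is at most
$$\eta k+(2+384/\eta)\cdot2k/\eta\le800k/\eta^2.$$
By the maximality of $\mathcal F$, every direct strand of price at least $\eta$ meets a marked cell.

Now discard from $\mathcal O$ the medium cycles and the heavy cycles that meet a marked cell. Also discard the cycles through $Y_0\cap U$ and the light cycles that meet a cell of $Y_0$. There are at most $M|Y_0|\le\eta k$ cycles of these last two kinds. The surviving cycles avoid $Y_0$.

Replace each survivor by a good cycle contained in its image in $G'$. This cycle is either a closed strand, or it splits into open strands that form a good cycle of the hub graph.

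Discard a heavy cycle if the strand containing its demand has a vertex in $Y\cap U$. That strand lies in a piece containing a cell of load above $M^+$. There are at most $2k/M^+$ such pieces, each with at most $r$ vertices of $Y$. So this step discards at most $\eta k$ cycles. Let $\mathcal O'$ be what remains.

For each heavy cycle of $\mathcal O'$, the strand containing its demand is direct and meets no marked cell. Its price is therefore below $\eta$. Omit these strands.

The other strands of $\mathcal O'$ form a configuration in every piece, because only strands of light cycles now meet cells. Each cycle of $\mathcal O'$ contributes at least $1-\eta$ to the value of these configurations in (1). Hence $\lambda\ge(1-\eta)|\mathcal O'|\ge|\mathcal O'|-\eta k$. Adding back the discarded cycles proves the lemma. ∎

## 8. Proof of Theorem 2

By Proposition 4, it suffices to find a packing of size at least $\nu-14\eta k$ when there is one atom. In parity mode, Lemmas 9 and 10 with $M=1$ already give this.

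In path mode, put $M_1=1$ and $M_{j+1}=M_j^+$. Maintain weights $\omega$ on $D$, initially all 1. Perform $T=\lfloor6\eta^{-1}\ln|D|\rfloor+1$ rounds of the following steps.

1. Let $w$ be $\omega$ scaled to total $Ck$, and form the cells.
2. For each $M\in\{M_1,\dots,M_{1/\eta}\}$, compute the packing of Lemma 9 and the marked cells of Lemma 10.
3. Double $\omega(e)$, once, for each demand $e$ that has an end in a cell of $w$-weight at most 1 marked in step 2.

Return the largest packing found. The running time is polynomial for fixed $\eta$.

Suppose that every packing found has size less than $\nu-14\eta k$. Fix a round. The cells, and hence their loads, do not depend on $M$. The intervals $(M_j,M_{j+1}]$ are disjoint, so for some $j$ there are at most $\eta k$ medium cycles. For this $j$, Lemmas 9 and 10 show that more than $\eta k$ heavy cycles meet marked cells.

Let $e$ be the demand of one of these cycles. Each demand is used at most once by $\mathcal O$, since it has an end in $U$. So the cell of $e$ with load above $M_j^+$ contains more than one end, and therefore has weight at most 1. It follows that $w(e)\le1$, and so both cells of $e$ have weight at most 1. Hence $\omega(e)$ is doubled.

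Thus each round doubles at least $\eta k$ of the at most $k$ demands used by $\mathcal O$. After $T$ rounds, one of them has weight at least $2^{\eta T}$.

On the other hand, the demands doubled in one round have total $w$-weight at most $800k/\eta^3=(\eta/2)\,Ck$. So the total of $\omega$ grows by a factor of at most $1+\eta/2$ per round. Therefore
$$2^{\eta T}\le|D|\,e^{\eta T/2}.$$
Since $\ln2-\frac12>\frac16$, this contradicts the choice of $T$. Theorem 2 follows, and with it Theorem 1. ∎
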